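# Smooth self-similar implosions of the relativistic Euler equations in every dimension and for every sound speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every d ≥ 2 and every ℓ > 1, the relativistic Euler equations in ℝ^{1+d} with pressure ϱ/ℓ have infinitely many smooth radial self-similar imploding solutions. We show that the possible blow-up exponents form an increasing sequence, determine its asymptotics, and prove that each exponent carries exactly one profile up to scaling. As a consequence, the complex defocusing wave equation blows up for every energy-supercritical pair (d,p) with d ≥ 4 and p odd, except possibly (4,5) and (5,3). The proof uses no computer assistance and no non-degeneracy hypothesis.

## 1. Introduction

Let $d\ge2$ and $\ell>1$, and let $g$ be the Minkowski metric. The relativistic Euler equations with pressure $\varrho/\ell$ are

$$\partial_\mu\big((\ell+1)\varrho\,u^\mu u^\nu+\varrho\,g^{\mu\nu}\big)=0,\qquad u_\mu u^\mu=-1.\tag{1}$$

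Call $\beta>0$ **admissible** if (1) has a $C^\infty$ solution on $\{t<0\}$ of the form

$$\varrho=|t|^{-\beta}\hat\varrho(Z),\qquad u=\frac{\big(1,\,-v(Z)\,x/|x|\big)}{\sqrt{1-v(Z)^2}},\qquad Z=\frac{|x|}{|t|},\tag{2}$$

with $\hat\varrho>0$ and $|v|<1$. Put

$$\beta_*=\frac{(d-1)(\ell+1)}{\ell+\sqrt\ell}<d-1 .$$

### Previous results

- Shao, Wei and Zhang [9] proved that every admissible exponent is less than $\beta_*$. They constructed one admissible exponent for $d=2,3$ and all $\ell>1$. For $d\ge4$ they did so when $\ell$ is below a threshold smaller than $2$, about $1.39$ for $d=4$ and $1.26$ for $d=5$. (They use $-u$ in place of $u$, which does not affect (1).)
- Buckmaster and Chen [2] gave a computer-assisted construction of infinitely many admissible exponents for the single pair $(d,\ell)=(4,5/3)$.
- The recent paper [11] proves analyticity and quantitative bounds for profiles with $d=4,5$ and $\ell$ near $1$.

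To our knowledge, existence was open for every pair with $d\ge4$ and $\ell\ge2$, and infinitely many profiles were known only for $(4,5/3)$.

### New results

**Theorem 1.** *Let $d\ge2$ and $\ell>1$ be arbitrary.*

*(a) The set of admissible exponents is an infinite sequence $\beta_1<\beta_2<\cdots$ converging to $\beta_*$.*

*(b) There is a real constant $\vartheta=\vartheta(d,\ell)$ such that, as $j\to\infty$,*

$$\beta_*-\beta_j=\frac{A}{j+\vartheta+o(1)},\qquad A=\frac{\ell+1}{8\sqrt\ell}\,(d+1-\beta_*)^2 .$$

*(c) For each $\beta_j$ the solution (2) is unique up to multiplying $\varrho$ by a constant. It is real analytic on $\{t\le0\}\setminus\{(0,0)\}$. As $Z\to\infty$, $Z^{\beta_j}\hat\varrho(Z)$ has a positive limit and $v(Z)$ has a limit in $(-1,1)$.*

This removes the restriction on $\ell$ from the main theorem of [9]. Parts (a) and (b) are new also for $d=2,3$.

**Corollary 2.** *Let $p$ be odd, and suppose that $d=4$ and $p\ge7$, or $d=5$ and $p\ge5$, or $d\ge6$ and $p\ge3$. Then there are smooth, compactly supported, complex-valued data for which $-\partial_t^2\phi+\Delta\phi=|\phi|^{p-1}\phi$ has no global smooth solution.*

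This was known for $d=4$, $p\ge29$ and for $d\ge5$, $p\ge17$ [10], and for $(d,p)=(4,7)$ [2]. Real-valued blow-up is known for $(d,p)=(9,3),(7,5),(6,7)$ [3], and for $d\ge4$ with $p$ sufficiently large [11]. Each result extends to higher dimensions. The new cases include the cubic equation for $d=6,7,8$ and the quintic equation for $d=5,6$.

### Method

The profile ODE has a sonic point, which merges with a saddle as $\beta\uparrow\beta_*$. The idea of finding smooth profiles near such a saddle-node is due to Merle, Raphaël, Rodnianski and Szeftel [7]. Their construction requires a certain series to be nonzero. Kristiansen and Szmolyan [6] relate this mechanism to non-analyticity of the centre manifold. In [2] the necessary information on Taylor coefficients is obtained by computer.

We avoid any such condition. We continue the separatrix of the saddle around the sonic point in the complex domain, and compare it with the solution that is regular at the origin. The difference is a complex function $\Gamma$ of the parameter, and admissibility becomes a condition on a phase (Proposition 7). A quasi-analyticity argument shows that $\Gamma$ vanishes to at most finite order at $\beta_*$ unless it vanishes identically (Proposition 8). Identical vanishing is excluded by analytic continuation to $\beta=0$, where the fluid is at rest (Lemma 4).

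The profile equation, the solution issuing from the origin, and the treatment of $Z=\infty$ come from [9]; we reprove what we need. Complex time and unfolded centre manifolds are standard in the theory of saddle-node unfoldings [5, 8]. The proof of Proposition 8 combines an argument of Ramis–Sibuya type with Watson's lemma.

## 2. The profile equation

Throughout, set

$$k=d-1,\quad c=\ell^{-1/2},\quad m=\frac{\beta\ell}{\ell+1},\quad m_*=\frac{k}{1+c},\quad a=k+1-m,\quad b=m-\ell .$$

Then $m=m_*$ corresponds to $\beta=\beta_*$, and $b-a\ell=-\ell(d+1-\beta)$.

For $\varrho>0$, system (1) is equivalent to two statements: $\partial_\mu(\varrho^{\ell/(\ell+1)}u^\mu)=0$, and $u$ annihilates the two-form $\mathrm d(\varrho^{1/(\ell+1)}u_\mu \mathrm dx^\mu)$. For a radial flow this form is a multiple of $\mathrm dt\wedge \mathrm d|x|$, so the second statement says that it vanishes. With $J=\frac{\ell}{\ell+1}\hat\varrho'/\hat\varrho$, the two equations become

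$$(Z-v)J=-m+\frac{kv}{Z}+\frac{(1-Zv)v'}{1-v^2},\qquad (1-Zv)J=mv+\frac{\ell(Z-v)v'}{1-v^2}.\tag{3}$$

Since $Z-v$ and $1-Zv$ never vanish together, (3) can be solved for $J$ exactly when

$$Z\big[(1-Zv)^2-\ell(Z-v)^2\big]v'=(1-v^2)\,\mathcal N,\qquad \mathcal N=m(1-v^2)Z-kv(1-Zv).\tag{4}$$

For $0<Z<1$ put $w=(Z-v)/(1-Zv)$, so that $\operatorname{artanh}w=\operatorname{artanh}Z-\operatorname{artanh}v$. Then (4) becomes

$$(1-\ell w^2)\frac{(1-Z^2)v'}{1-v^2}=M:=m(1-w^2)-k+\frac{kw}{Z},\tag{5}$$

or equivalently

$$Z(1-Z^2)(1-\ell w^2)\,w'=(1-w^2)\big[Z(a+bw^2)-kw\big].\tag{6}$$

We also write (6) as $(1-Z^2)w'=f(w,Z)$, where $f=(1-w^2)\big(1-\frac{M}{1-\ell w^2}\big)$. Note that

$$M=kw\Big(\frac1Z-\chi(w)\Big),\qquad \chi(w)=\frac{k-m}{kw}+\frac{mw}{k}.$$

Define

$$\varepsilon=\chi(c)-1=\frac{(1-c^2)(m_*-m)}{kc}.\tag{7}$$

At $w=c$ the bracket in (6) equals $kc\,[Z(1+\varepsilon)-1]$. An admissible profile has $w(0)=0$ and $w(1)=1$, so it takes the value $c$ in $(0,1)$, and the bracket must vanish there. Hence $\varepsilon>0$, that is, $m<m_*$.

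From now on $0\le m\le m_*$. We put $Z_1=1/(1+\varepsilon)$ and call $(Z_1,c)$ the *sonic point*. In this range of $m$, the function $\chi$ is convex on $(0,\infty)$, with $\chi'(c)<0$ and $\chi(1)=1$.

For $m<m_*$, the polynomial $P(w)=a-kw+bw^2$ satisfies $P(c)=kc\varepsilon>0$ and $P(1)=1-\ell<0$. It therefore has exactly one root $w_*\in(c,1)$, and $P'(w_*)<0$. Consequently

$$f_w(w_*,1)>0,\qquad f(w,1)>0\quad\text{for }w_*<w<1.\tag{8}$$

We use the Briot–Bouquet theorem [4] with a parameter. Suppose $\Phi(z,V,m)$ is analytic near $(0,V_0,m_0)$, with $\Phi=0$ and $\Phi_V<0$ at that point. Then $zV'=\Phi$ has a unique solution that is analytic in $(z,m)$ near $(0,m_0)$ and equals $V_0$ there. No other solution has the same limit as $z\downarrow0$, because a nonzero difference of two such solutions would grow like a negative power of $z$.

**Lemma 3.**

*(a) For $0\le m\le m_*$, equation (6) has a unique solution $w_F$ on $(0,Z_1)$ with $w_F(0+)=0$. It is odd and analytic near $0$. It satisfies $0<w_F<c$ and $M\ge0$, and it tends to $c$ as $Z\uparrow Z_1$.*

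*(b) For $0\le m<m_*$, equation (6) has an analytic solution $w_S$ on $(Z_1,1]$ with $w_S(1)=w_*$. It satisfies $c<w_S<1$ and tends to $c$ as $Z\downarrow Z_1$.*

*Both solutions extend holomorphically in $(Z,m)$ near every point of their domains.*

*Proof.* The Briot–Bouquet theorem applies at $(Z,w)=(0,0)$, where $\Phi_V=-k$, and at $(1,w_*)$, where $\Phi_V=-f_w/2$. This gives the local solutions, and $w_F$ is odd by uniqueness. Analytic dependence on $m$ persists wherever (6) is regular.

The functions $M$ and $\mathcal N$ have the same sign. Consider a solution with $|w|<1$ and $\ell w^2\ne1$, other than the solution $v\equiv0$ for $m=0$. At a zero of $\mathcal N$ we have $v'=0$, and hence

$$\frac{\mathrm d\mathcal N}{\mathrm dZ}=m(1-v^2)+kv^2>0 .$$

So at each of its zeros, $M$ passes from negative to positive values.

(a) If $m=0$, then $w_F=Z$ and $Z_1=c$. Let $m>0$, and let $(0,Z_0)\subset(0,1)$ be the maximal interval on which $w_F$ exists with $|w_F|<c$.

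We have $w_F'(0)=a/(k+1)>0$ and $f(0,Z)=a>0$, so $w_F>0$. Also $M(0+)=m/(k+1)>0$, so $M>0$ throughout. Thus $v$ is increasing and

$$1/Z>\chi(w_F)>\chi(c)=1/Z_1 .$$

This gives $Z_0\le Z_1$, and it gives $w_F\to c$ if $Z_0=Z_1$.

Suppose $Z_0<Z_1$. Since $v$ is monotone, $w_F$ has a limit at $Z_0$, which equals $c$ by maximality. As $M(Z_0,c)>0$, we get $w_F'\to-\infty$. This contradicts $w_F<c$.

(b) Let $(Z_0,1)\subset(0,1)$ be the maximal interval on which $c<w_S<1$. Since $M(1,w_*)=1-\ell w_*^2<0$, we have $M<0$ throughout. Thus $v$ is increasing, and convexity gives $1/Z<\chi(w_S)\le\chi(c)$. So $Z_0\ge Z_1$, and $w_S$ has a limit at $Z_0$.

This limit is not $1$, because $w\equiv1$ is a solution. By maximality it is $c$. If $Z_0>Z_1$, then $M(Z_0,c)<0$, so $w_S'\to-\infty$ as $Z\downarrow Z_0$. This contradicts $w_S>c$. ∎

## 3. Crossing the sonic point

Let $\mathcal S$ be the set of $m\in[0,m_*)$ for which $w_F$ extends across $Z_1$ as a $C^\infty$ solution of (6). Let $\mathcal S_0\subset\mathcal S$ be the set of $m$ for which $w_S$ provides such an extension.

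**Lemma 4.** *Any such extension is analytic, hence unique. Each of $\mathcal S$ and $\mathcal S_0$ either equals $[0,m_*)$ or has no accumulation point in $[0,m_*)$. For $\mathcal S_0$ the second alternative holds.*

*Proof.* Consider the vector field

$$\dot Z=Z(1-Z^2)(1-\ell w^2),\qquad \dot w=(1-w^2)\big[Z(a+bw^2)-kw\big].$$

Its Jacobian at the sonic point is

$$\begin{pmatrix}0&-2Z_1(1-Z_1^2)/c\\ (1-c^2)kc/Z_1&(1-c^2)cZ_1(b-a\ell)\end{pmatrix}.$$

The determinant is positive and the trace is negative, so the point is a hyperbolic sink. No eigenvector is vertical. Hence smooth solutions of (6) through the sonic point are the same as smooth invariant curves through it.

Fix $m_0\in[0,m_*)$. By the Poincaré–Dulac theorem with parameters [1], there are analytic coordinates $q=(X,Y)$ centred at the sink and depending analytically on $m$ near $m_0$, in which the field takes one of two forms:

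- **(I)** $\dot q=B(m)q$, where no ratio of eigenvalues of $B(m)$ is an integer $\ge2$.
- **(II)** $\dot X=\lambda_1X$, $\dot Y=\lambda_2Y+\nu X^n$, where $n\ge2$ is an integer, $\lambda_1,\lambda_2,\nu$ are analytic in $m$, and $|\lambda_2/\lambda_1-n|<1/2$.

To see the dependence on $m$, first remove the terms that are nonresonant at $m_0$, up to a high finite order, by a polynomial change of variables analytic in $m$. Let $\phi_s$ and $\phi^0_s$ be the flows of the resulting field and of the normal form. Then $\phi^0_{-s}\circ\phi_s$ converges as $s\to\infty$, uniformly on a complex neighbourhood of $(0,m_0)$, and the limit is the required conjugacy.

We now list the smooth invariant curves through $0$. Such a curve is tangent to an eigenvector, with eigenvalue $\mu_1$ say. Let $\mu_2$ be the other eigenvalue. Suppose the eigenline is invariant, and write the curve as a graph $\varphi(z)=O(z^2)$ over it. Then

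$$z\varphi'=\big(\mu_2/\mu_1+O(z)\big)\varphi .$$

Smoothness forces $\varphi=0$ unless $\mu_2/\mu_1$ is an integer $\ge2$.

In case (I), the curves are therefore exactly the real eigenlines. In case (II), the only curve tangent to the $Y$-axis is $X=0$. The other curves solve $\lambda_1XY'=\lambda_2Y+\nu X^n$, whose smooth solutions are

$$Y=CX^n\quad\text{with}\quad(\lambda_2-n\lambda_1)C+\nu=0 .$$

All these curves are analytic.

The graphs of $w_F$ and $w_S$ are trajectories converging to the sink. Choose points $q_F(m)$ and $q_S(m)$ on them, at two fixed values of $Z$ close to $Z_1(m_0)$, whose forward orbits stay in the chart. These points are nonzero and analytic in $m$. By the list above, $m\in\mathcal S$ if and only if

$$\text{(I)}\quad\det(q_F,Bq_F)=0,\qquad\qquad\text{(II)}\quad X_F\big[(\lambda_2-n\lambda_1)Y_F+\nu X_F^n\big]=0 .$$

Moreover, $m\in\mathcal S_0$ if and only if in addition

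$$\text{(I)}\quad\det(q_F,q_S)=0,\qquad\qquad\text{(II)}\quad X_F^nY_S=Y_FX_S^n .$$

So near every point of $[0,m_*)$, each set is the common zero set of finitely many analytic functions. The dichotomy follows by connectedness.

Finally, $w_F=Z$ when $m=0$. If $0\in\mathcal S_0$, then $w_S=Z$ on $(Z_1,1]$ by analyticity, contradicting $w_S(1)<1$. Hence $\mathcal S_0\ne[0,m_*)$. ∎

**Lemma 5.** *An exponent $\beta>0$ is admissible if and only if $m\in\mathcal S$ and the extension of $w_F$ exceeds $w_S$ immediately to the right of $Z_1$. In that case the conclusions of Theorem 1(c) hold.*

*Proof.* An admissible profile equals $w_F$ on $(0,Z_1)$, so $m\in\mathcal S$. It has $w(1)=1>w_*$. By uniqueness it cannot meet $w_S$ on $(Z_1,1)$, so it lies above $w_S$ there.

Conversely, suppose the extension $w$ exceeds $w_S$ just to the right of $Z_1$. It continues to $(Z_1,1)$ between the solutions $w_S$ and $1$.

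*Reaching $Z=1$.* With $\eta=\operatorname{artanh}Z$ we have $w_\eta=f(w,Z)$. By (8) there is $\alpha>0$ such that, for large $\eta$, the difference $w-w_S$ grows exponentially as long as $w\le w_*+\alpha$. Hence $w>w_*+\alpha$ at arbitrarily large $\eta$. For each $\alpha'>0$, the function $f$ has a positive lower bound on $[w_*+\alpha,1-\alpha']$ when $\eta$ is large. Therefore $w\to1$.

It follows that $(\operatorname{artanh}w)_\eta\to P(1)/(1-\ell)=1$, so $1-w=O(e^{-\eta})$. Since $M(1,1)=0$, equation (5) gives $(\operatorname{artanh}v)_\eta=O(e^{-\eta})$. Thus $v$ has a limit in $(-1,1)$ at $Z=1$.

*Reaching $Z=\infty$.* In the variable $y=1/Z$, equation (4) reads

$$\big[(\ell-1)(1-yv)^2+(1-y^2)(1-v^2)\big]v_y=(1-v^2)\big[m(1-v^2)-kv(y-v)\big].$$

The left bracket is positive on $[0,1]\times[-1,1]$ except at $(1,1)$, and $v=\pm1$ are solutions. So $v$ continues uniquely and analytically to all $y\in[0,1]$, with $|v|<1$.

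*The density.* Now (3) determines an analytic function $J$ on $[0,\infty)$, odd near $0$. This determines $\hat\varrho$ up to a constant factor. Since $v$ is odd and $\hat\varrho$ is even, (2) is analytic for $t<0$. The first equation of (3) gives

$$J=\frac{y}{1-yv}\Big[-m+kyv-\frac{y(y-v)v_y}{1-v^2}\Big]=-my+O(y^2),$$

which is analytic at $y=0$. Hence $|x|^\beta\varrho=Z^\beta\hat\varrho$ is a positive analytic function of $y=-t/|x|$ near $y=0$. This proves the remaining claims. ∎

## 4. The equation near the critical exponent

We now use $\varepsilon$ as the parameter and take it small.

### 4.1. A normal form

Put

$$\xi=\frac1Z-1,\qquad G(w)=\frac1k\Big(\frac aw+bw\Big),\qquad W=G(w)-G(c).$$

Then $G(c)=1+\varepsilon$ and $kG'(c)=-\ell(d+1-\beta)<0$. So $W$ is a decreasing analytic coordinate near $w=c$. Equation (6) becomes

$$\xi\,W\,W_\xi=\Lambda\,(W-\xi+\varepsilon),\qquad \Lambda=\frac{kw(1-w^2)G'(w)}{2+\xi}\cdot\frac{G(w)-G(c)}{\ell w^2-1}.$$

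The function $\Lambda(\xi,W,\varepsilon)$ is analytic near the origin. By direct evaluation and (7),

$$\lambda:=\Lambda(0,0,0)=\frac{(\ell-1)(d+1-\beta_*)^2}{4k}>0,\qquad \frac\lambda\varepsilon=\frac{2A}{\beta_*-\beta}.\tag{9}$$

Substituting $W=(\xi-\varepsilon)(1+\xi V)$ gives

$$\xi(\xi-\varepsilon)V_\xi=\frac{\Lambda V}{1+\xi V}-1-(2\xi-\varepsilon)V .\tag{10}$$

With $U=V-1/\lambda$ this takes the form

$$\xi(\xi-\varepsilon)U_\xi=\lambda U+h(\xi,U,\varepsilon),\qquad h(0,U,0)=0,\tag{11}$$

where $h$ is real for real arguments. Set $\kappa=\lambda/3$. Fix $r>0$ so small that the substitutions are valid and $h$ is holomorphic near the polydisc $\{|\xi|,|\varepsilon|\le r,\ |U|\le1\}$, and that on this polydisc

$$|h|\le\kappa,\qquad|h_U|\le\kappa.\tag{12}$$

Let $U_F(\xi,\varepsilon)$ and $U_S(\xi,\varepsilon)$ correspond to $w_F$ and $w_S$. We check that both enter the polydisc.

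*The solution $U_S$.* For small $\varepsilon>0$, the root $w_*$ of $G=1$ is close to $c$, and $W=-\varepsilon$ at $\xi=0$. Hence $V$ is analytic at $\xi=0$. Equation (10) gives $V(0)=1/(\Lambda(0,-\varepsilon,\varepsilon)+\varepsilon)$. Thus

$$U_S\text{ is analytic at }\xi=0,\qquad U_S(0,\varepsilon)=O(\varepsilon).\tag{13}$$

*The solution $U_F$.* Let $\varepsilon=0$. From $M\ge0$ and convexity,

$$\xi\ge\chi(w_F)-\chi(c)\ge|\chi'(c)|\,(c-w_F).$$

So $0<1+\xi V=W/\xi\le C$ for small $\xi>0$. With $s=1/\xi$, equation (10) reads

$$V_s=1-BV,\qquad B=\frac{\Lambda}{1+\xi V}-2\xi .$$

For large $s$ the coefficient $B$ has a positive lower bound, so $V$ is bounded. Then $B\to\lambda$, and so $V\to1/\lambda$. That is,

$$U_F(\xi,0)\to0\quad\text{as }\xi\downarrow0.\tag{14}$$

### 4.2. Complex time

Define

$$\xi(\tau,\varepsilon)=\frac{\varepsilon}{1-e^{\varepsilon\tau}}=-\frac1\tau+\varepsilon E(\varepsilon\tau),\qquad E(\zeta)=\frac1{1-e^\zeta}+\frac1\zeta .$$

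Then $\xi_\tau=\xi(\xi-\varepsilon)$, so (11) becomes

$$\mathcal U_\tau=\lambda\,\mathcal U+h\big(\xi(\tau,\varepsilon),\mathcal U,\varepsilon\big).\tag{15}$$

The function $E$ is holomorphic and bounded, say by $C_0$, on

$$\mathcal Z=\big\{\zeta:\operatorname{dist}(\zeta,\,2\pi i\mathbb Z\setminus\{0\})>1/2\big\}.$$

By (14) we can fix $T\ge4/r$ with $|U_F(1/T,0)|<1$. Then fix $\varepsilon_0\le\min\{1/T,\ r,\ r/(2C_0)\}$ so small that the following hold.

- The function $U_0(\varepsilon):=U_F(\xi(-T,\varepsilon),\varepsilon)$ is holomorphic for $|\varepsilon|<\varepsilon_0$, with $|U_0|<1$. This is possible by Lemma 3.
- For $0<\varepsilon<\varepsilon_0$ we have $m>0$ and $|U_S(0,\varepsilon)|<1$.
- The equation $\lambda U+h(\varepsilon,U,\varepsilon)=0$ has a holomorphic root $U_1(\varepsilon)$ for $|\varepsilon|<\varepsilon_0$, with $U_1(0)=0$ and $|U_1|<1$.

Put

$$\sigma(\varepsilon)=\lambda+h_U(\varepsilon,U_1(\varepsilon),\varepsilon).$$

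This function is holomorphic, real for real $\varepsilon$, and satisfies $\sigma(0)=\lambda$.

Given a complex $\varepsilon$ with $|\varepsilon|<\varepsilon_0$, call $\tau$ **allowed** if $|\tau|>T/2$ and $\varepsilon\tau\in\mathcal Z$. Then $|\xi(\tau,\varepsilon)|<r$. A **descending path** is a piecewise linear path of allowed points, parametrized by arclength $s$, with $\mathrm d\tau/\mathrm ds=-e^{i\theta(s)}$ and $|\theta(s)|\le\pi/4$.

**Lemma 6.** *Along a descending path, a solution of (15) that starts in $\{|\mathcal U|\le1\}$ exists and stays there. The distance between two such solutions shrinks at least by the factor $e^{-\kappa s}$.*

*Proof.* We have $\lambda\cos\theta\ge2\kappa$. So (12) gives

$$\frac{\mathrm d}{\mathrm ds}|\mathcal U|\le-2\kappa|\mathcal U|+\kappa,\qquad \frac{\mathrm d}{\mathrm ds}|\mathcal U-\tilde{\mathcal U}|\le-\kappa\,|\mathcal U-\tilde{\mathcal U}|.\qquad∎$$

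## 5. The quantization rule

Let $0<\varepsilon<\varepsilon_0$, and define

$$\Omega=\{\tau:\ 0\le\operatorname{Im}\tau\le\pi/\varepsilon,\ \ |\operatorname{Re}\tau|+\operatorname{Im}\tau\ge T\},$$

$$\Omega_-=\{\tau\in\Omega:\ \operatorname{Re}\tau\le-T-\operatorname{Im}\tau\},\qquad L=\{\operatorname{Im}\tau=\pi/\varepsilon\}.$$

All points of $\Omega$ are allowed. The ray $(-\infty,-T]$ corresponds to $\xi>\varepsilon$, that is, to $Z<Z_1$. The line $L$ corresponds to $0<\xi<\varepsilon$, that is, to $Z_1<Z<1$. The sonic point corresponds to $\operatorname{Re}\tau\to-\infty$.

By (13), $\mathcal U_S(\tau)=U_S(\xi(\tau,\varepsilon),\varepsilon)$ is a holomorphic solution of (15), of modulus less than $1$, on a right half-plane. Each $\tau\in\Omega$ is reached from there by a descending path in $\Omega$: follow $L$ to the left, then go down to $\tau$ in the direction $-e^{i\pi/4}$. These paths depend continuously on $\tau$. By Lemma 6, $\mathcal U_S$ therefore extends holomorphically to a neighbourhood of $\Omega$, with $|\mathcal U_S|\le1$ on $\Omega$. On $L$ it is real and represents $w_S$.

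Similarly, let $\mathcal U_F$ be the solution with $\mathcal U_F(-T)=U_0(\varepsilon)$. It extends along straight segments to $\Omega_-$, with $|\mathcal U_F|\le1$. On $(-\infty,-T]$ it is real and represents $w_F$.

Define

$$\delta=\mathcal U_F-\mathcal U_S\ \text{ on }\Omega_-,\qquad\qquad\Gamma(\varepsilon)=\delta(-T).$$

Then

$$\delta_\tau=\big(\lambda+h_U(\xi,\mathcal U_F,\varepsilon)+\rho\big)\delta,\qquad \rho=\int_0^1\big[h_U(\xi,\mathcal U_F-s\delta,\varepsilon)-h_U(\xi,\mathcal U_F,\varepsilon)\big]\,\mathrm ds.\tag{16}$$

For real $\tau\le-T$, Lemma 6 gives

$$|\rho|\le C|\delta|\le2Ce^{\kappa(\tau+T)},\tag{17}$$

with $C$ independent of $\varepsilon$. So we may define

$$I(\varepsilon)=\int_{-\infty}^{-T}\rho\,\mathrm d\tau,\qquad K(\varepsilon)=\Gamma(\varepsilon)\exp\Big(\frac{i\pi\sigma(\varepsilon)}{\varepsilon}-I(\varepsilon)\Big).$$

**Proposition 7.** *For $0<\varepsilon<\varepsilon_0$,*

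$$m\in\mathcal S\iff K\in\mathbb R,\qquad m\in\mathcal S_0\iff K=0,\qquad \beta\text{ is admissible}\iff K\in(0,\infty).$$

*Proof.* Fix $\varepsilon$ and let $\operatorname{Re}\tau\to-\infty$ in $\Omega_-$. Both $\delta$ and $\xi-\varepsilon$ decay exponentially. Along horizontal descending paths,

$$\frac{\mathrm d}{\mathrm ds}|\mathcal U_F-U_1|\le-\kappa|\mathcal U_F-U_1|+C|\xi-\varepsilon|,$$

so $\mathcal U_F-U_1$ decays exponentially as well. Hence the coefficient in (16) tends to $\sigma$ exponentially, uniformly in $\operatorname{Im}\tau$.

It follows that $e^{-\sigma\tau}\delta$ has a limit that does not depend on $\operatorname{Im}\tau$. On the real axis $h_U(\xi,\mathcal U_F,\varepsilon)$ is real. Integrating (16) there shows that the limit is a positive multiple of $\Gamma e^{-I}$. Reading the same limit on $L$ gives

$$\lim_{s\to-\infty}e^{-\sigma s}\,\delta(s+i\pi/\varepsilon)=C_\varepsilon K,\qquad C_\varepsilon>0.\tag{18}$$

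On $L$, equation (15) has real coefficients, so $\overline{\mathcal U_F}$ also solves it. Thus $\operatorname{Im}\mathcal U_F$ solves a homogeneous linear equation along $L$, whose coefficient tends to $\sigma$ exponentially. So either $\operatorname{Im}\mathcal U_F$ vanishes identically on $L\cap\Omega_-$, or $e^{-\sigma s}\operatorname{Im}\mathcal U_F$ has a nonzero limit. Since $\operatorname{Im}\mathcal U_F=\operatorname{Im}\delta$ on $L$, (18) gives

$$K\in\mathbb R\iff\mathcal U_F\text{ is real on }L\cap\Omega_- .$$

The function $z=e^{\varepsilon\tau}=1-\varepsilon/\xi$ is a real analytic coordinate near $\xi=\varepsilon$. It maps the far left part of $\Omega_-$ onto a punctured upper half-disc.

If $\mathcal U_F$ is real on $L$, then it is bounded on this half-disc and real on both boundary radii. By Schwarz reflection and Riemann's removable singularity theorem it is analytic at $z=0$. Hence $m\in\mathcal S$.

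Conversely, let $m\in\mathcal S$. By Lemma 4, $U_F$ is meromorphic near $\xi=\varepsilon$ and real on the real axis. By the identity theorem, $\mathcal U_F$ is real on $L$. This proves the first equivalence.

When $m\in\mathcal S$, the values of $\mathcal U_F$ on $L$ represent the extension of $w_F$. There

$$G(w_F)-G(w_S)=\xi(\xi-\varepsilon)\,\delta .$$

Since $G$ is decreasing and $\xi(\xi-\varepsilon)<0$, the difference $w_F-w_S$ has the sign of $\delta$. If $K\ne0$, this is the sign of $K$, by (18). If $K=0$, then $\Gamma=0$ and $\delta\equiv0$. The other two equivalences now follow from the definition of $\mathcal S_0$ and from Lemma 5. ∎

It remains to show that the argument of $\Gamma$ cannot cancel the rapid rotation of $e^{i\pi\sigma/\varepsilon}$. For $\theta\in\{0,\pm\pi/4\}$ put

$$\Sigma_\theta=\{\varepsilon\in\mathbb C:\ 0<|\varepsilon|<\varepsilon_0,\ |\arg\varepsilon+\theta|<5\pi/12\}.$$

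**Proposition 8.** *The function $\Gamma$ extends holomorphically to $\Sigma_0$, with $|U_0-\Gamma|\le1$. There are an integer $q\ge0$ and a complex number $\gamma\ne0$ such that*

$$\Gamma(\varepsilon)=\gamma\,\varepsilon^q\,(1+O(\varepsilon))\qquad\text{as }\varepsilon\to0\text{ in }\Sigma_0 .$$

*Proof.* **Step 1: extension to a sector of opening greater than $\pi$.** For an integer $N\ge1/\varepsilon_0$, consider the polygonal path

$$T+Ne^{i\theta}\ \to\ T\ \to\ iT\ \to\ -T .$$

We claim that it is descending whenever $\varepsilon\in\Sigma_\theta$ or $|\varepsilon|<1/N$. Its directions are as required, and $|\tau|\ge T/\sqrt2$ along it. On the last two segments $|\varepsilon\tau|<1$. On the first segment there are two cases.

- If $|\varepsilon|<1/N$, then $|\varepsilon\tau|<2$.
- If $\varepsilon\in\Sigma_\theta$, then $\varepsilon\tau$ lies within distance $1$ of the sector $|\arg\zeta|\le5\pi/12$. That sector has distance $2\pi\sin(\pi/12)>3/2$ from $2\pi i\mathbb Z\setminus\{0\}$.

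In all cases $\varepsilon\tau\in\mathcal Z$, which proves the claim.

Solve (15) along this path with initial value $0$, and write the final value as $U_0(\varepsilon)-\Gamma_N^\theta(\varepsilon)$. By Lemma 6, $\Gamma^\theta_N$ is holomorphic on $\Sigma_\theta\cup\{|\varepsilon|<1/N\}$ and satisfies $|U_0-\Gamma^\theta_N|\le1$. Moreover,

$$|\Gamma^\theta_{N+1}-\Gamma^\theta_N|\le e^{-\kappa N}\quad\text{on }\Sigma_\theta\cup\{|\varepsilon|<1/(N+1)\}.\tag{19}$$

So $\Gamma_N^\theta$ converges uniformly on $\Sigma_\theta$.

For real $\varepsilon>0$, the sector $|\arg(\tau-T)|\le\pi/4$ consists of allowed points. The solution $\mathcal U_S$ extends to it along horizontal paths, with modulus at most $1$, and this extension agrees with the earlier one on $[T,\infty)$. Lemma 6 then gives $|\Gamma-\Gamma_N^\theta|\le e^{-\kappa N}$.

Thus the three limits all equal $\Gamma$ on $(0,\varepsilon_0)$. By the identity theorem they define a holomorphic extension of $\Gamma$, bounded by $2$, to

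$$\{0<|\varepsilon|<\varepsilon_0,\ |\arg\varepsilon|<2\pi/3\}.$$

**Step 2: a Gevrey expansion.** Fix an integer $N_0\ge1/\varepsilon_0$. Put $\Delta_{N_0}=\Gamma^0_{N_0}$, and $\Delta_n=\Gamma^0_n-\Gamma^0_{n-1}$ for $n>N_0$. Then $\Gamma=\sum_n\Delta_n$ on $\Sigma_0$. By (19), $|\Delta_n|\le Ce^{-\kappa n}$ on $\Sigma_0\cup\{|\varepsilon|<1/n\}$.

By Cauchy's estimate, the Taylor coefficients of $\Delta_n$ at $0$ satisfy $|\Delta_{n,j}|\le Ce^{-\kappa n}n^j$. Hence, for every $\varepsilon\in\Sigma_0$ and $q\ge0$,

$$\Big|\Delta_n(\varepsilon)-\sum_{j<q}\Delta_{n,j}\varepsilon^j\Big|\le3Ce^{-\kappa n}(2n|\varepsilon|)^q .$$

Indeed, if $2n|\varepsilon|\le1$ we sum the tail of the Taylor series, and otherwise we bound each term on the left separately.

Put $\gamma_j=\sum_n\Delta_{n,j}$. Summing over $n$ and using $n^q\le q!\,(2/\kappa)^qe^{\kappa n/2}$ gives

$$\Big|\Gamma(\varepsilon)-\sum_{j<q}\gamma_j\varepsilon^j\Big|\le C'q!\,\Big(\frac{4|\varepsilon|}{\kappa}\Big)^q\qquad(\varepsilon\in\Sigma_0,\ q\ge0).\tag{20}$$

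If some $\gamma_j$ is nonzero, the proposition follows.

**Step 3: some $\gamma_j$ is nonzero.** Suppose they all vanish. Multiply (20) by $(\kappa/(8|\varepsilon|))^q/q!$ and sum over $q$. This gives

$$|\Gamma(\varepsilon)|\le2C'e^{-\kappa/(8|\varepsilon|)}\quad\text{on }\Sigma_0 .$$

By Step 1, $F(z)=\Gamma(z^{-4/3})$ is holomorphic and bounded by $2$ on a half-plane $\operatorname{Re}z\ge z_0$. On the real axis it is $O(e^{-\kappa z^{4/3}/8})$.

Let $\mu>0$. The function $e^{\mu(z-z_0)}F(z)$ has exponential type, and it is bounded on the real ray and on the line $\operatorname{Re}z=z_0$. By the Phragmén–Lindelöf principle in the two quadrants, it is bounded on the half-plane. It is then bounded by its supremum on the boundary line, which is at most $2$. Letting $\mu\to\infty$ gives $F\equiv0$.

So $\Gamma\equiv0$, and by Proposition 7 the set $\mathcal S_0$ contains an interval. This contradicts Lemma 4. ∎

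## 6. Proofs of the main results

*Proof of Theorem 1.* Part (c) is contained in Lemma 5.

For $\varepsilon\in\Sigma_0$, the ray from $-T$ to $-\infty$ is descending. Solve (15) along it with the initial values $U_0(\varepsilon)$ and $U_0(\varepsilon)-\Gamma(\varepsilon)$, both of which lie in the closed unit disc. Estimate (17) still holds, so $I$ extends holomorphically to $\Sigma_0$.

As $\varepsilon\to0$ in $\Sigma_0$, both initial values converge, and $\xi(\tau,\varepsilon)\to-1/\tau$. By dominated convergence, $I(\varepsilon)$ has a limit. Together with Proposition 8, this shows that

$$H(\varepsilon)=\log\big(\varepsilon^{-q}\Gamma(\varepsilon)\big)-I(\varepsilon)$$

is holomorphic for small $\varepsilon\in\Sigma_0$ and has a finite limit at $0$. Cauchy's estimate gives $H'(\varepsilon)=O(1/\varepsilon)$ on the positive axis.

For small $\varepsilon>0$ we therefore have $K=|K|e^{i\Theta}\ne0$, where

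$$\Theta(\varepsilon)=\frac{\pi\sigma(\varepsilon)}{\varepsilon}+\operatorname{Im}H(\varepsilon).$$

For some real constant $\Theta_0$, this phase satisfies

$$\Theta(\varepsilon)=\frac{\pi\lambda}{\varepsilon}+\Theta_0+o(1),\qquad \Theta'(\varepsilon)=-\frac{\pi\lambda}{\varepsilon^2}+O\Big(\frac1\varepsilon\Big).$$

So $\Theta$ increases strictly to $+\infty$ as $\varepsilon\downarrow0$. By Proposition 7, for small $\varepsilon>0$,

$$m\in\mathcal S\iff\Theta\in\pi\mathbb Z,\qquad\qquad\beta\text{ is admissible}\iff\Theta\in2\pi\mathbb Z .$$

Thus the admissible exponents near $\beta_*$ form an infinite sequence increasing to $\beta_*$.

We also see that $\mathcal S\ne[0,m_*)$. By Lemma 4, $\mathcal S$ has only finitely many points in each compact subinterval of $[0,m_*)$. No $\beta\ge\beta_*$ is admissible, so (a) follows.

Let $\varepsilon_j$ correspond to $\beta_j$. There is an integer $j_0$ such that $\Theta(\varepsilon_j)=2\pi(j+j_0)$ for all large $j$. By (9),

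$$\frac{A}{\beta_*-\beta_j}=\frac{\lambda}{2\varepsilon_j}=j+j_0-\frac{\Theta_0}{2\pi}+o(1).$$

This is (b). ∎

*Proof of Corollary 2.* We use [10, Theorem 1.1], which in our notation reads as follows.

> Let $d\ge4$, let $p\ge3$ be odd, put $\ell=1+4/(p-1)$, and assume $d-1>\ell+\sqrt\ell$. Suppose that for some $m\in(\ell,m_*)$, equation (4) has a solution $v:[0,\infty)\to(-1,1)$ of the form $v(Z)=Z\tilde v(Z^2)$ with $\tilde v\in C^\infty([0,\infty))$. Then the conclusion of Corollary 2 holds for $(d,p)$.

The inequality $d-1>\ell+\sqrt\ell$ is equivalent to $m_*>\ell$. When it holds, Theorem 1 supplies the required profile for every large $j$.

Finally, $\ell+\sqrt\ell$ equals $3+\sqrt3<5$ for $p=3$ and $2+\sqrt2<4$ for $p=5$. For $p\ge7$ it is at most $5/3+\sqrt{5/3}<3$. These bounds give the stated ranges, which are all the pairs permitted by the quoted theorem. ∎
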